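\documentclass[twoside,a4paper]{IEEEtran}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\set}[1]{\mathcal{#1}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Hb}{H_{\mathrm{b}}}
\newcommand{\RBM}{R_{\mathrm{BM}}}
\newcommand{\Csbs}{C_{\mathrm{sbs}}}

\begin{document}

\title{The Capacity of a State-Dependent DMC with a Causal Helper Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
A helper that does not know the message describes the IID state of a
discrete memoryless channel to the encoder, causally and at a limited
rate. It is shown that no algorithm approximates the resulting capacity
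to within any fixed number of bits, and that none computes it to a
prescribed precision even if the help is one bit per channel use. The
capacity therefore has no computable single-letter or finite-letter
characterization. On an explicit family of channels, it exceeds the
block-Markov rate of Lapidoth and Wang by arbitrarily many bits. The
proof constructs channels whose capacities encode the sofic values of
subgroup tests, which are uncomputable by a theorem of Bowen, Chapman,
Lubotzky, and Vidick. It also shows that the capacity of the discrete
memoryless relay channel is uncomputable.
\end{abstract}

\section{Introduction and Problem Setup}\label{sec:intro}

When the encoder observes the state of a state-dependent discrete
memoryless channel (SD-DMC) causally, the capacity is given by Shannon's
single-letter formula \cite{shannon}. Lapidoth and Wang \cite{LW} asked
what happens when the state is observed instead by a helper, which may
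pass the encoder one symbol from a fixed set $\set{T}$ per channel use.
They determined the capacity when the helper knows the message, when the
decoder knows the state, and when the helper must operate symbol by
symbol. In the general case they found symbol-by-symbol helpers to be
suboptimal and improved on them with a block-Markov scheme. Single-letter
formulas have since been found for a helper that cribs the past channel
inputs \cite{LS} and for a noncausal helper that knows the message
\cite{LWY}. The original problem has, to our knowledge, remained open,
with the block-Markov rate as a lower bound and the cribbing capacity as
an upper bound.

One might hope that the block-Markov rate is the capacity. It is not, and
the shortfall can be arbitrarily large (Example~\ref{ex:gap} ahead). One
might then look for a more elaborate scheme, with more auxiliary random
variables or more letters. Our main result is that this search cannot
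succeed: no algorithm approximates the capacity to within any fixed
number of bits (Theorem~\ref{thm:main}). Every computable bound, lower or
upper, is thus arbitrarily far from the capacity on some channels. The
capacity remains uncomputable when $|\set{T}|=2$.

The source of the uncomputability is the negative resolution of the
Aldous--Lyons conjecture \cite{BCLV,BCV}, which builds on
$\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. It shows that one cannot compute
the best average score that finitely many permutations can obtain in a
local test. We design a channel on which every good code must match each
channel use with earlier ones. The matchings are close to permutations,
and the rate of the code records their score.

Capacity is known to be uncomputable for channels with memory \cite{EP},
and the solvability of network coding problems, where the network is part
of the input, is undecidable \cite{Li}. Agarwal \cite{Agarwal} asked
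whether finite-letter characterizations can fail to exist for memoryless
networks. Our models are memoryless and have three terminals. One of them
is the relay channel \cite{CEG} (Theorem~\ref{thm:relay}), for whose
capacity a characterization was recently proposed \cite{Ponniah} and a
counterexample given \cite{Shiu}.

Two of our devices come from the examples in \cite{LW}: an input that
selects which state component acts as noise \cite[Sec.~III-A]{LW}, and a
channel that works only if the encoder names a state component correctly
\cite[Sec.~III-B]{LW}. That it can pay to forward past states through a
second input is known from multiple-access channels \cite{LSmac}.

\subsection{The channel model}

All alphabets are finite, logarithms are to base two, and
$[n]=\{1,\ldots,n\}$. An SD-DMC has states $S_1,S_2,\ldots$ that are
independent and identically distributed (IID) according to $P_S$, and it
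has a memoryless law $W(y|x,s)$. The message $M$ is independent of the
states. At time $i$ the helper and the encoder produce
\begin{equation}
T_i=h_i(S^i)\in\set{T},\qquad X_i=f_i(M,T^i),
\end{equation}
and the decoder guesses $M$ from $Y^n$. The \emph{causal-helper capacity}
$C$ is the supremum of the rates at which the average probability of
error can be made to vanish.

We write $\Csbs$ for the capacity when $T_i$ may depend only on $S_i$. It
equals $\max I(U;Y)$, where $U$ is independent of $S$, the help $T$ is a
function of $S$, and $X$ is a function of $(U,T)$ \cite[Sec.~II-A]{LW}.
The block-Markov rate \cite[Sec.~IV]{LW} is
\begin{multline}\label{eq:BM}
\RBM=\sup\min\bigl\{I(U;Y|V,U_0),\\
I(U,U_0;V,Y)-I(V;T|Y)\bigr\},
\end{multline}
where the supremum is over the joint laws
$P_SP_{U_0U}P_{T|SU_0}P_{X|UT}P_{V|T}W$ with $P_{T|SU_0}$ and $P_{X|UT}$
deterministic.

We need two more models. A \emph{two-input channel} has IID states
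$S_i^\circ\in\set{S}^\circ$, outputs in $\set{Y}^\circ$, and a memoryless
law $W^\circ(y|x,z,s)$. The encoder's input $X_i$ is a function of $M$
and the past states $S_1^\circ,\ldots,S_{i-1}^\circ$. The second input
$Z_i\in\set{Z}$ is a function of the past states alone. We denote the
capacity by $C^\circ$. A \emph{relay channel} has a memoryless law
$W(y,v|x,z)$, where $X_i$ is a function of $M$, and the relay's input
$Z_i$ is a function of its past observations $V^{i-1}$.

In all three models the capacity equals
\begin{equation}\label{eq:multiletter}
\sup\frac1n I(M;Y^n),
\end{equation}
where the supremum is over $n$, over the finite-valued $M$ independent of
the states, and over the admissible mappings. Fano's inequality gives one
direction. The other holds because repeating a blocklength-$n$ scheme
creates a memoryless channel from $M$ to $Y^n$. A channel is
\emph{rational} if all the probabilities that define it are rational. It
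can then be the input to an algorithm.

\subsection{Subgroup tests}

Let $\mathsf{F}$ be a free group on finitely many generators, with
identity $e$. Let $\Omega\subset\mathsf{F}$ consist of the words whose
length is at most some given positive integer. A \emph{subgroup test}
assigns a rational score $r(\Omega')\in[0,1]$ to every
$\Omega'\subseteq\Omega$. Choosing a permutation of a finite set
$\set{P}$ for each generator defines a right action of $\mathsf{F}$ on
$\set{P}$. The \emph{sofic value} of the test is
\begin{equation}\label{eq:val}
\val=\sup\frac{1}{|\set{P}|}\sum_{p\in\set{P}}
r\bigl(\{w\in\Omega\colon pw=p\}\bigr),
\end{equation}
where the supremum is over all such finite actions. In \cite{BCLV} a test
is presented as a random choice among finitely many $\{0,1\}$-valued
challenges; $r$ is the probability of passing it. The following is proved
in \cite{BCLV} together with its companion \cite{BCV}.

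\begin{theorem}[Bowen, Chapman, Lubotzky, Vidick]\label{thm:BCLV}
No algorithm, given a subgroup test and a rational $\theta>0$, outputs a
rational number within $\theta$ of $\val$.
\end{theorem}

\medskip

Section~\ref{sec:results} states our results and derives them from two
reductions. Section~\ref{sec:keys} proves the first reduction and gives
the counterexample to the optimality of \eqref{eq:BM}.
Section~\ref{sec:test} proves the second, with one lemma deferred to the
appendix. Section~\ref{sec:conclusion} concludes.

\section{Capacity Results}\label{sec:results}

\subsection{The capacity is uncomputable}

\begin{theorem}\label{thm:main}
Let $\delta>0$ be any constant.
\begin{enumerate}
\item No algorithm, given a rational SD-DMC and $|\set{T}|$, outputs a
rational number within $\delta$ bits of $C$.
\item No algorithm, given a rational SD-DMC and a rational $\epsilon>0$,
outputs a rational number within $\epsilon$ bits of the causal-helper
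capacity for $|\set{T}|=2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:relay}
Let $\delta>0$ be any constant. No algorithm, given a rational relay
channel, outputs a rational number within $\delta$ bits of its capacity.
\end{theorem}

\medskip

The proofs rest on the following two reductions, neither of which uses
Theorem~\ref{thm:BCLV}.

\begin{theorem}\label{thm:keys}
From a rational two-input channel one can compute each of the following:
\begin{enumerate}
\item an integer $\eta$, a rational SD-DMC, and a set $\set{T}$ with
\begin{equation}
0\le 2C-C^\circ-\eta\le 4;
\end{equation}
\item an integer $\eta$, a rational $p>0$, and a rational SD-DMC whose
capacity for $|\set{T}|=2$ satisfies
\begin{equation}
-1\le C/p-C^\circ-\eta\le 4.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:test}
From a subgroup test and a rational $\theta\in(0,1)$ one can compute
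integers $C_0$ and $\rho\ge1/\theta$ and a rational two-input channel
with
\begin{equation}\label{eq:test}
|C^\circ-C_0-\rho\,\val|\le 5\theta\rho.
\end{equation}
The same holds with a relay channel and its capacity in place of the
two-input channel and $C^\circ$.
\end{theorem}

\begin{IEEEproof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:relay}]
Given a test and $\theta$, apply Theorem~\ref{thm:test} and then the
first part of Theorem~\ref{thm:keys}. If $\hat C$ is within $\delta$ of
$C$, then $(2\hat C-\eta-C_0)/\rho$ is within $(2\delta+9)\theta$ of
$\val$. If we apply the second part instead, and $\hat C$ is within $p$
of $C$, then $(\hat C/p-\eta-C_0)/\rho$ is within $10\theta$ of $\val$.
If $\hat C$ is within $\delta$ of the capacity of the relay channel, then
$(\hat C-C_0)/\rho$ is within $(\delta+5)\theta$ of $\val$. Since
$\theta$ is arbitrary, each of the three algorithms would contradict
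Theorem~\ref{thm:BCLV}.
\end{IEEEproof}

\medskip

By a \emph{finite-letter expression} we mean the maximum of a computable
continuous function, such as a minimum of sums and differences of mutual
informations, over the joint laws of a prescribed product form. The
function, the product form, the number of letters, and the sizes of the
auxiliary alphabets may depend on the channel and on $|\set{T}|$ in any
computable way.

\begin{corollary}\label{cor:letters}
No finite-letter expression is within a bounded number of bits of $C$ on
all channels. Nor can an algorithm list, for every rational channel,
upper bounds on $C$ whose infimum is within a bounded number of bits of
$C$. Both statements also hold for the relay channel.
\end{corollary}

\begin{IEEEproof}
A finite-letter expression can be evaluated to within one bit by
searching a fine enough grid. As to the second statement,
\eqref{eq:multiletter} allows us to list lower bounds whose supremum is
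the capacity. If the infimum of the upper bounds exceeded the capacity by
at most an integer $\delta$, we could run both lists until they came
within $\delta+1$ of each other.
\end{IEEEproof}

\subsection{Bounded description rates}

The two parts of Theorem~\ref{thm:main} cannot be merged. For a fixed
$\set{T}$, the computable quantity $\Csbs$ is within a constant of $C$:

\begin{proposition}
$\Csbs\le C\le\Csbs+2\log|\set{T}|$.
\end{proposition}

\begin{IEEEproof}
Only the upper bound needs proof. Given $(M,S^{i-1})$, the pair
$(Y_i,T_i)$ is independent of $Y^{i-1}$. Hence $I(M;Y^n,T^n)$ is at most
the sum over $i$ of
\begin{multline}
H(Y_i,T_i|T^{i-1})-H(Y_i,T_i|M,S^{i-1})\\
=I(S^{i-1};Y_i,T_i|T^{i-1})+I(M;Y_i,T_i|S^{i-1}).
\end{multline}
The first term is at most $I(S^{i-1};M,S_i,T_i|T^{i-1})$, and hence at
most $\log|\set{T}|$, because $(M,S_i)$ is independent of $S^{i-1}$. The
second is at most $\Csbs+\log|\set{T}|$, because fixing $S^{i-1}$ makes
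$T_i$ a function of $S_i$ and $X_i$ a function of $(M,T_i)$.
\end{IEEEproof}

\section{A Channel Input for the Helper}\label{sec:keys}

\subsection{Proof of Theorem~\ref{thm:keys}}

We let the encoder supply both inputs of the two-input channel, but we
protect every value of the second input with a random key. The help is
just long enough for one key. The helper therefore decides on the second
input, and it has no room left to describe the rest of the current state.
Idle times, which occur at random, allow it to report past states.

Let $\lambda\ge\log|\set{Y}^\circ|$ be a positive integer. Let
$p\in(0,1)$ be rational, and let $\kappa\ge2$ be a power of two. Assume
that $|\set{T}|\ge\kappa$ and
\begin{equation}\label{eq:params}
\lambda\log\frac{|\set{T}|}{\kappa}\le1,\qquad
\eta=4\lambda^2+2\lambda\log\kappa.
\end{equation}
The state of the SD-DMC is $(\Theta,K,S^\circ)$, with independent
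components. Here $\Theta$ is Bernoulli$(p)$, and $K$ is uniform over the
mappings $\set{Z}\to[\kappa]$. A time is \emph{active} if $\Theta=1$ and
\emph{idle} otherwise. The input is $(x,z,k,w)$, with $k\in[\kappa]$ and
$w\in\{0,1\}^\eta$. The output is
\begin{equation}
Y=\begin{cases}
\text{``idle''}&\text{if }\Theta=0,\\
\text{``wrong key''}&\text{if }\Theta=1,\ k\ne K(z),\\
(Y^\circ,w)&\text{if }\Theta=1,\ k=K(z),
\end{cases}
\end{equation}
where $Y^\circ\sim W^\circ(\cdot|x,z,S^\circ)$.

\emph{Converse part.} We show that
\begin{equation}\label{eq:keyconv}
C\le p\,(C^\circ+\eta+4).
\end{equation}
Condition on $\Theta^n$ and on the states at the idle times. These are
independent of $M$, so on average this does not decrease $I(M;Y^n)$.
Number the active times $1,\ldots,n'$. Since $\Ex[n']=np$, it suffices to
prove that $I(M;Y^{n'})\le n'(C^\circ+\eta+4)$ under every such
conditioning.

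Let $\Pi_i=(K_j,S_j^\circ)_{j<i}$. The input at the $i$-th active time is
a function of $(M,\Pi_i,T_i)$. Denote its first two components by
$(X_i,Z_i)$, and let $e_i$ be the probability that its key is wrong. Let
$M'$ be a copy of $M$ that is independent of everything else, and let
$Z_i'$ be the second component of the input computed from
$(M',\Pi_i,T_i)$.

Given $(M,M',\Pi_i,T_i)$, we have two guesses for entries of $K_i$.
Describing which of them are wrong takes at most $2\Hb(e_i)$ bits, where
$\Hb$ is the binary entropy function. The expected number of entries that
are then known is at least $1+\Pr(Z_i\ne Z_i')-2e_i$. Since $(M,M')$ is
independent of the states,
\begin{multline}
I(K_i;T_i|\Pi_i)\\
\ge\bigl(1+\Pr(Z_i\ne Z_i')-2e_i\bigr)\log\kappa-2\Hb(e_i).
\end{multline}
As $H(T_i|\Pi_i)\le\log|\set{T}|$ and $\log\kappa\ge1$, we obtain
\begin{equation}\label{eq:tight}
H(T_i|K_i,\Pi_i)+\Pr(Z_i\ne Z_i')\le\xi(e_i),
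\end{equation}
where $\xi(t)=\log(|\set{T}|/\kappa)+2t\log\kappa+2\Hb(t)$.

Let $\tilde T_i$ be the most likely value of $T_i$ given $(K_i,\Pi_i)$.
Then $\Pr(\tilde T_i\ne T_i)\le H(T_i|K_i,\Pi_i)$, because a law whose
largest mass is $t$ has entropy at least $-\log t\ge1-t$. Use the
encoder's mapping to compute $\tilde X_i$ from $(M,\Pi_i,\tilde T_i)$ and
$\tilde Z_i$ from $(M',\Pi_i,\tilde T_i)$. By \eqref{eq:tight}, the pair
$(\tilde X_i,\tilde Z_i)$ differs from $(X_i,Z_i)$ with probability at
most $\xi(e_i)$. Draw
$\tilde Y_i\sim W^\circ(\cdot|\tilde X_i,\tilde Z_i,S_i^\circ)$, using
the same channel noise as for $Y_i^\circ$, so that the two outputs agree
whenever the two pairs do.

Given $M'$ and $K^{n'}$, the inputs $(\tilde X_i,\tilde Z_i)$ form an
admissible scheme for the two-input channel. Therefore
\begin{equation}\label{eq:sim}
I(M;\tilde Y^{n'})\le I(M;\tilde Y^{n'}|M',K^{n'})\le n'C^\circ.
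\end{equation}
Either the key is wrong, or it is right and $Y_i^\circ=\tilde Y_i$, or it
is right and $Y_i^\circ\ne\tilde Y_i$. Hence
\begin{equation}\label{eq:three}
H(Y_i|\tilde Y_i)\le\log3+(1-e_i)\eta+\xi(e_i)\log|\set{Y}^\circ|.
\end{equation}
The inequalities $\Hb(t)\le2\sqrt t$ and $4\lambda\sqrt t\le1+4\lambda^2t$,
together with \eqref{eq:params}, give
\begin{equation}\label{eq:four}
\log3+(1-t)\eta+\lambda\xi(t)\le\eta+4,\qquad t\in[0,1].
\end{equation}
Since $I(M;Y^{n'})\le I(M;\tilde Y^{n'})+\sum_iH(Y_i|\tilde Y_i)$, the
bounds \eqref{eq:sim}--\eqref{eq:four} establish \eqref{eq:keyconv}.

\emph{Direct part, first statement.} Take $p=1/2$ and
$\kappa\ge2\lambda|\set{S}^\circ|$, and let $\set{T}$ be the disjoint
union of $[\kappa]$ and $\set{S}^\circ$. This meets \eqref{eq:params}.
The helper uses $[\kappa]$ at active times and $\set{S}^\circ$ at idle
times, so all three terminals know which times are active.

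We run $N$ codes for the two-input channel in round-robin order, and the
helper keeps a queue of the states it has yet to report. At an active
time at which the queue has fewer than $N$ entries, the next use of the
two-input channel is performed: the helper sends $K(z)$; the encoder
sends $(x,z,K(z),w)$, with $\eta$ fresh message bits in $w$; and
$S^\circ$ joins the queue. Other active times are wasted. At an idle time
the helper reports and removes the oldest entry, if there is one.

When a use is performed, all the earlier states of the same code have
been reported, so the encoder can compute both $x$ and $z$. The queue
length is a symmetric random walk on $\{0,\ldots,N\}$ with holding at the
ends, and its stationary law is uniform. The fraction of times at which a
use is performed thus tends to $N/(2N+2)$. Letting $N\to\infty$ gives
$C\ge(C^\circ+\eta)/2$.

\emph{Direct part, second statement.} Take $\kappa=|\set{T}|=2$, and set
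$\nu=\lceil\log(|\set{S}^\circ|+1)\rceil$, $N=(\nu+1)(\lambda+\eta)$, and
$p=N^{-2}$. We run one code and divide time into frames of length
$N+\nu$. During the first $N$ times of a frame, the helper sends
$T_i=K_i(z)$ and the encoder sends $(x,z,T_i,w)$, where $(x,z,w)$ belongs
to the next use of the code. The first active time among these, if there
is one, performs that use, and the decoder recognizes it. During the last
$\nu$ times, the helper reports the state $S^\circ$ of that use, or that
no use took place. The long-run number of uses per unit time is
\begin{equation}
\frac{1-(1-p)^N}{N+\nu}\ge p\,\frac{N-1/2}{N+\nu}
\ge p\Bigl(1-\frac1{\lambda+\eta}\Bigr).
\end{equation}
Since $C^\circ\le\lambda$, this gives $C\ge p\,(C^\circ+\eta-1)$.
\hfill\IEEEQED

\subsection{The block-Markov scheme is suboptimal}

\begin{example}\label{ex:gap}
Let $x$, $z$, and $S^\circ$ take values in $\{0,1\}^j$, with $S^\circ$
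uniform, and let
\begin{equation}
Y^\circ=(x\oplus S^\circ,z).
\end{equation}
Construct the SD-DMC and $\set{T}$ as for the first statement of
Theorem~\ref{thm:keys}, with $\lambda=2j+1$.
\end{example}

\begin{claim}
In Example~\ref{ex:gap}, $C-\RBM\ge j/2-2$.
\end{claim}

\begin{IEEEproof}
The choice $Z_i=S_{i-1}^\circ$ shows that $C^\circ\ge j$, so
$C\ge(j+\eta)/2$.

The first term in \eqref{eq:BM} is at most $I(U;Y,T|U_0,\Theta)$, to
which idle times contribute nothing. Fixing $U_0$ and $\Theta=1$ puts us
in the setting of the above converse, with $n'=1$ and $M=U$. There,
\begin{equation}
I(U;Y,T)\le I(U;\tilde Y|M',K)+H(Y|\tilde Y)+H(T|K).
\end{equation}
The first term is zero, because $\tilde Z$ is a function of $(M',K)$ and
$S^\circ$ is uniform and independent of $(U,M',K)$. By \eqref{eq:tight},
\eqref{eq:three}, and \eqref{eq:four}, the other two sum to at most
$\eta+4$. Hence $\RBM\le(\eta+4)/2$.
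\end{IEEEproof}

\section{A Channel for Every Subgroup Test}\label{sec:test}

In this section we prove Theorem~\ref{thm:test}. We drop the superscript
$\circ$ from states and outputs.

The channel consists of parallel \emph{slots}. In each slot a data word
is corrupted by one of two noise words, and a bit that we call the
\emph{demand} selects which. The second input also holds two words per
slot, and a bit that we call the \emph{supply} selects the one that the
decoder sees. Not knowing the demand, the second terminal forwards both
noise words at some later time. The data gets through if the supply at
that time repeats the demand. We choose the demands and supplies so that
they can be matched only along a group action.

\subsection{Demands and supplies}

Let $\Gamma=\{1,2\}\times\Omega$, viewed as a subset of the group
$\mathbb{Z}\times\mathsf{F}$, whose identity we denote by $o$. A
\emph{type} is a pair $(\gamma,\gamma')$ with $\gamma\in\Gamma$,
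$\gamma'\in\Gamma\cup\{o\}$, and $\gamma\gamma'\in\Gamma$. Number the
types $1,\ldots,N$. Choose a prime $m>2N$ with $|\Omega|2^{-m}\le\theta$.

A \emph{register} is a pair $(b,\gamma)\in\mathbb{Z}_m\times\Gamma$.
Number the registers $1,\ldots,L$, and give Register~$k$ the weight
\begin{equation}\label{eq:weights}
\omega_k=(L+1)^L+(L+1)^{k-1}.
\end{equation}
A \emph{letter} $a\in\set{A}=\{0,1\}^L$ has one bit $a[b,\gamma]$ per
register. A \emph{label} $\beta\in\{0,1\}^m$ has one bit $\beta[b]$ per
$b\in\mathbb{Z}_m$. We write $a[b,o]$ for $\beta[b]$. The score $r(a)$ of
a letter is the score that the test assigns to the set
\begin{equation}\label{eq:score}
\bigl\{w\in\Omega\colon a[b,(1,w)]=a[b,(1,e)]\text{ for all }b\bigr\}.
\end{equation}

Each slot $g$ has a demand $\tau_g(a,\beta)\in\{0,1\}$, a supply
$\sigma_g(a)\in\{0,1\}$, and a shift $\gamma_g\in\Gamma$. For a positive
integer $\mu$, the slots are the following.
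\begin{itemize}
\item For each register $k=(b,\gamma)$ there are $\mu\omega_k$ identical
\emph{copy slots}, with shift $\gamma$ and
\begin{equation}
\tau_g=\beta[b],\qquad\sigma_g=a[b,\gamma].
\end{equation}
\item For each $d\in[N]$ and $b\in\mathbb{Z}_m$ there is one
\emph{product slot}. If $(\gamma,\gamma')$ is the $d$-th type, its shift
is $\gamma$ and
\begin{subequations}
\begin{align}
\tau_g&=\beta[b]\cdot a[b+d,\gamma'],\\
\sigma_g&=a[b,\gamma]\cdot a[b+d,\gamma\gamma'].
\end{align}
\end{subequations}
\end{itemize}
Let $G$ be the number of slots.

Given four length-$n$ sequences of letters and labels
$(a_i^{(l)},\beta_i^{(l)})$, $l\in[4]$, we count the distinct demands and
supplies:
\begin{subequations}
\begin{align}
N_\tau&=\sum_{i,g}\bigl|\{\tau_g(a_i^{(l)},\beta_i^{(l)})\colon l\in[4]\}\bigr|,\\
N_\sigma&=\sum_{i,g}\bigl|\{\sigma_g(a_i^{(l)})\colon l\in[4]\}\bigr|.
\end{align}
\end{subequations}
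Let $\varphi$ map sequences of $n$ labels to sequences of $n$ letters.
Its \emph{deficiency} is
\begin{equation}
\Delta(\varphi)=\max\frac1n\Ex[N_\tau-N_\sigma].
\end{equation}
The maximum is over the joint laws of four label sequences, each of which
is uniform, with the letter sequences obtained by applying $\varphi$.
Four equal sequences show that $\Delta(\varphi)\ge0$. Let $r(\varphi)$ be
the expectation of $\frac1n\sum_ir(a_i)$ when $\varphi$ is applied to a
uniform label sequence.

\begin{lemma}\label{lem:rigid}
One can compute from $\Omega$ and $m$ a positive integer $c$ such that,
for all $n$, $\mu$, and $\varphi$,
\begin{equation}
r(\varphi)\le\val+|\Omega|2^{-m}+c\bigl(\Delta(\varphi)+1/\mu\bigr).
\end{equation}
\end{lemma}

\begin{IEEEproof}
See the appendix.
\end{IEEEproof}

\medskip

We now fix integers
\begin{equation}\label{eq:choice}
\mu\ge\frac c\theta,\quad\rho\ge\frac L\theta,\quad
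f\ge\frac c\theta\,(16L+8m+4\rho).
\end{equation}

\subsection{Good codes have small deficiency}

Our two channels share the following components. The \emph{noise}
$V=(V[g,t])_{g\in[G],t\in\{0,1\}}$ consists of independent uniform
$f$-bit words. The second input $Z$ takes values in the same alphabet.
The encoder supplies a letter $A$, one $f$-bit data word $B[g]$ per slot,
and a $\rho$-bit word $Q$. Given a label $\beta$, define $D$ and $E$ by
\begin{subequations}\label{eq:DE}
\begin{align}
D[g]&=Z[g,\sigma_g(A)],\\
E[g]&=B[g]\oplus V[g,\tau_g(A,\beta)].
\end{align}
\end{subequations}
Let $Q'$ be $Q$ with all but its first $\lfloor\rho\,r(A)\rfloor$ bits
set to zero.

For a blocklength-$n$ scheme, let
$\bar r=\frac1n\sum_i\Ex[r(A_i)]$. Let $\bar d$ be the average over $i$
of the expected total variation distance between the uniform law and the
conditional law of $\beta_i$ given $(S^n,\beta^{i-1})$.

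\begin{lemma}\label{lem:info}
Let the states $S_i$ be IID, independent of $M$, and uniform over a
product set, with $V_i$ one of the coordinates of $S_i$. Let $Z_i$ be a
function of $S^{i-1}$, let $B_i$ be a function of $(M,S^{i-1})$, and let
$(A_i,\beta_i)$ be a function of $(M,S^i)$. If
\begin{equation}\label{eq:hyp}
H(E^n|M,D^n)\le n(2L+\rho),\qquad\bar d\le\frac{\theta}{4cG},
\end{equation}
then $\bar r\le\val+4\theta$.
\end{lemma}

\begin{IEEEproof}
\emph{Four runs with the same states.} Write $\Xi=(A^n,\beta^n)$.
Consider any joint law of $S^n$ and
$\boldsymbol{\Xi}=(\Xi^{(1)},\ldots,\Xi^{(4)})$ under which each
$(S^n,\Xi^{(l)})$ is distributed like $(S^n,\Xi)$. We claim that
\begin{equation}\label{eq:fourruns}
\Ex[N_\tau-N_\sigma]\le n\theta/c.
\end{equation}
Given $(S^n,\boldsymbol{\Xi})$, draw four messages independently, with
$M^{(l)}\sim P_{M|S^n\Xi}(\cdot|S^n,\Xi^{(l)})$. Each $(M^{(l)},S^n)$ is
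then distributed like $(M,S^n)$, and running the scheme on it produces
$\Xi^{(l)}$. Let $\mathbf{M}$, $\mathbf{D}$, and $\mathbf{E}$ collect the
messages and the outputs \eqref{eq:DE} of the four runs.

All four runs have the same $Z^n$, of which $\mathbf{D}$ shows $N_\sigma$
words. Thus $H(\mathbf{D}|\boldsymbol{\Xi})\le f\,\Ex[N_\sigma]$, and by
\eqref{eq:hyp},
\begin{equation}\label{eq:up}
H(\mathbf{E}|\mathbf{M},\boldsymbol{\Xi})\le f\,\Ex[N_\sigma]+4n(2L+\rho).
\end{equation}
Given $(\mathbf{M},\boldsymbol{\Xi},S^{i-1})$, the earlier outputs
$\mathbf{E}^{i-1}$ and the time-$i$ data words are known. Hence
$\mathbf{E}_i$ reveals $N_{\tau,i}$ words of $V_i$, where $N_{\tau,i}$ is
the contribution of time $i$ to $N_\tau$. Since $S_i$ is uniform and
independent of $S^{i-1}$,
\begin{multline}
H(\mathbf{E}_i|\mathbf{M},\boldsymbol{\Xi},\mathbf{E}^{i-1})
\ge I(S_i;\mathbf{E}_i|\mathbf{M},\boldsymbol{\Xi},S^{i-1})\\
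\ge f\,\Ex[N_{\tau,i}]-I(S_i;\mathbf{M},\boldsymbol{\Xi}|S^{i-1}).
\end{multline}
Summing over $i$ gives
\begin{equation}\label{eq:down}
H(\mathbf{E}|\mathbf{M},\boldsymbol{\Xi})
\ge f\,\Ex[N_\tau]-I(S^n;\mathbf{M},\boldsymbol{\Xi}).
\end{equation}
The messages are conditionally independent, and each is independent of
$S^n$, so
\begin{align}
I(S^n;\mathbf{M},\boldsymbol{\Xi})
&\le H(\boldsymbol{\Xi})+H(\mathbf{M})-H(\mathbf{M}|S^n,\boldsymbol{\Xi})\nonumber\\
&\le H(\boldsymbol{\Xi})+\sum_lI(M^{(l)};\Xi^{(l)}|S^n)\nonumber\\
&\le8n(L+m).\label{eq:leak}
\end{align}
Now \eqref{eq:fourruns} follows from \eqref{eq:up}, \eqref{eq:down},
\eqref{eq:leak}, and the choice of $f$.

\emph{Passing to uniform labels.} For each $i$, use fresh randomness to
couple $\beta_i$ maximally with a uniform label $\tilde\beta_i$,
conditionally on $(S^n,\beta^{i-1})$. Then $\tilde\beta_i$ is uniform
given $(S^n,\beta^{i-1},\tilde\beta^{i-1})$. So $\tilde\beta^n$ is
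uniform and independent of $S^n$, and
$\sum_i\Pr(\tilde\beta_i\ne\beta_i)=n\bar d$.

By the functional representation lemma \cite[App.~B]{EK}, we may write
$\Xi$ as a function of $(S^n,\Upsilon,\tilde\beta^n)$, where $\Upsilon$
is finite-valued and independent of $(S^n,\tilde\beta^n)$. Each value of
$(S^n,\Upsilon)$ thus defines a mapping
$\varphi\colon\tilde\beta^n\mapsto A^n$, and $\bar r=\Ex[r(\varphi)]$.

Given $(S^n,\Upsilon)$, draw four uniform label sequences from a joint
law that attains $\Delta(\varphi)$, and compute $\Xi^{(l)}$ from the
$l$-th. The result is a joint law to which \eqref{eq:fourruns} applies.
Replacing the labels $\beta_i^{(l)}$ with $\tilde\beta_i^{(l)}$ changes
$\Ex[N_\tau]$ by at most $4Gn\bar d\le n\theta/c$. Hence
$\Ex[\Delta(\varphi)]\le2\theta/c$, and averaging Lemma~\ref{lem:rigid}
over $\varphi$ completes the proof.
\end{IEEEproof}

\subsection{The two-input channel}

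To keep the encoder from controlling the labels, we obtain them by
hashing. Choose an integer $q$ with
\begin{equation}\label{eq:q}
\sqrt{2^m(L+\rho+1)/q}\le\theta/(4cG).
\end{equation}
The state is $S=(J,V)$, where $J$ is independent of $V$ and uniform over
the mappings $\{0,1\}^q\to\{0,1\}^m$. The encoder's input is $(U,A,B,Q)$,
with $U\in\{0,1\}^q$. The label is $\beta=J(U)$, and the output is
\begin{equation}
Y=(U,A,D,E,Q').
\end{equation}
We prove \eqref{eq:test} with $C_0=q+Gf$.

\emph{Direct part.} Fix an action of $\mathsf{F}$ on a finite set
$\set{P}$. Index the times by $(\ell,p)\in[\Lambda]\times\set{P}$, in
order of increasing block number $\ell$. The group
$\mathbb{Z}\times\mathsf{F}$ acts on $\mathbb{Z}\times\set{P}$ by
$(\ell,p)(d,w)=(\ell-d,pw)$. Let $M=(U^n,B^n,Q^n)$ be uniform, and set
\begin{equation}\label{eq:scheme}
A_i[b,\gamma]=\beta_{i\gamma}[b],\qquad Z_i[g,t]=V_{i\gamma_g}[g,t],
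\end{equation}
where labels and noise words with $\ell\le0$ are taken to be zero. These
inputs involve only the states of earlier blocks, so they are admissible.

Let $j$ be a time in the first $\Lambda-2$ blocks, let $g$ be a slot, and
let $i=j\gamma_g^{-1}$. For both kinds of slots, \eqref{eq:scheme} gives
$\sigma_g(A_i)=\tau_g(A_j,\beta_j)$. The decoder thus recovers $B_j[g]$
as $E_j[g]\oplus D_i[g]$. It also recovers every $U_i$ and the first
$\lfloor\rho\,r(A_i)\rfloor$ bits of every $Q_i$.

The labels are IID uniform. For $i=(\ell,p)$ with $\ell\ge2$, the set
\eqref{eq:score} therefore equals $\{w\in\Omega\colon pw=p\}$, except
with probability at most $|\Omega|2^{-m}\le\theta$. Since $M$ is uniform,
$I(M;Y^n)$ is at least the expected number of recovered bits. Letting
$\Lambda\to\infty$ and optimizing over the action yields
\begin{equation}
C^\circ\ge C_0+\rho(\val-\theta)-1\ge C_0+\rho(\val-2\theta).
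\end{equation}

\emph{Converse part.} It suffices to consider schemes with
$I(M;Y^n)\ge nC_0$. Since $D^n$ is a function of $(A^n,S^n)$,
\begin{align}
I(M;Y^n)&\le H(Y^n|S^n)\nonumber\\
&\le H(U^n|S^n)+n(L+Gf+\rho\bar r).\label{eq:cut1}
\end{align}
For the same reason, $I(M;D^n)\le H(D^n|S^n)\le nL$, so
\begin{align}
I(M;Y^n)&\le nL+H(Y^n|D^n)-H(E^n|M,D^n)\nonumber\\
&\le n(C_0+2L+\rho)-H(E^n|M,D^n).\label{eq:cut2}
\end{align}
This gives the first condition in \eqref{eq:hyp}.

For the second we use the argument of the leftover hash lemma \cite{ILL}.
Let $P_i$ be the conditional law of $U_i$ given $(S^{i-1},\beta^{i-1})$,
and let $p_i$ be its largest mass. Then
\begin{align}
H(U_i|S^n,U^{i-1})&\le H(U_i|S^{i-1},\beta^{i-1})\nonumber\\
&\le1+(1-\Ex[p_i])\,q.
\end{align}
By \eqref{eq:cut1}, $H(U^n|S^n)\ge n(q-L-\rho)$. The average of
$\Ex[p_i]$ over $i$ is thus at most $(L+\rho+1)/q$. Because $(M,S^{i-1})$
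is independent of $(S_i,\ldots,S_n)$,
\begin{equation}
\Pr(\beta_i=y\,|\,S^n,\beta^{i-1})=\sum_{u\colon J_i(u)=y}P_i(u).
\end{equation}
As a function of $J_i$, this has mean $2^{-m}$ and variance at most
$2^{-m}p_i$. The expected total variation distance at time $i$ is
therefore at most $\sqrt{2^m\Ex[p_i]}$. Jensen's inequality and
\eqref{eq:q} now give the second condition in \eqref{eq:hyp}.

By Lemma~\ref{lem:info}, $\bar r\le\val+4\theta$. Substituting this and
$L\le\theta\rho$ into \eqref{eq:cut1} gives
$C^\circ\le C_0+\rho(\val+5\theta)$.

\subsection{The relay channel}

Here the encoder knows no states, and we let it choose the labels. Fix an
integer $k$ with
\begin{equation}\label{eq:k}
\sqrt{(L+\rho)/k}\le\theta/(4cG).
\end{equation}
The encoder's input is $(\beta,A,B,Q)$. The relay's input is $Z$, and it
observes $S=V$. The decoder always observes $Y'=(\beta,D,E)$. With
probability $1/k$, independently of everything else, it also observes
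$(A,Q')$. Denote the capacity of this channel by $C_1$.

\emph{Direct part.} Use \eqref{eq:scheme} with $M=(\beta^n,B^n,Q^n)$
uniform. The previous analysis gives
\begin{equation}
C_1\ge m+Gf+\rho(\val-2\theta)/k.
\end{equation}

\emph{Converse part.} It suffices to consider schemes with
$I(M;Y^n)\ge n(m+Gf)$. Conditioning on the times at which $(A,Q')$ is
observed shows that
\begin{equation}\label{eq:relay1}
I(M;Y^n)\le I(M;{Y'}^n)+n(L+\rho\bar r)/k,
\end{equation}
so $I(M;{Y'}^n)\ge n(m+Gf)-n(L+\rho)/k$. As in \eqref{eq:cut2},
\begin{equation}
I(M;{Y'}^n)\le n(L+m+Gf)-H(E^n|M,D^n),
\end{equation}
and the first condition in \eqref{eq:hyp} follows. The encoder's inputs
are functions of $M$, so $H({Y'}^n|M)\ge H(E^n|M)=nGf$. Hence
\begin{equation}\label{eq:relay2}
I(M;{Y'}^n)\le H(\beta^n)+nGf,
\end{equation}
and $H(\beta^n)\ge nm-n(L+\rho)/k$. Since $\beta^n$ is independent of
$S^n$, the chain rule and the inequalities of Pinsker and Jensen give
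$\bar d\le\sqrt{(L+\rho)/k}$. By \eqref{eq:k}, Lemma~\ref{lem:info}
applies, and with \eqref{eq:relay1} and \eqref{eq:relay2} it yields
\begin{equation}
C_1\le m+Gf+\rho(\val+5\theta)/k.
\end{equation}

Finally, take $k$ independent copies of this channel in parallel. The
capacity is $kC_1$: we can run $k$ codes side by side, and conversely
every code for the parallel channel can be run serially on one copy. The
parallel channel thus satisfies \eqref{eq:test} with $C_0=k(m+Gf)$. This
completes the proof of Theorem~\ref{thm:test}.\hfill\IEEEQED

\section{Concluding Remarks}\label{sec:conclusion}

A memoryless channel does not relate one time to another, so it may seem
odd that its capacity can depend on how permutations compose. The
relations are created by the code. The helper must forward a noise word
without knowing which of two is needed, and the encoder must later pick
the right one. The two must therefore agree on which later time serves
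which earlier time. Because a letter both answers old demands and makes
new ones, these agreements compose.

A helper that knows the message also knows the demands. It can forward
only the word that is needed, and no matching is required. This is
consistent with the single-letter formula in \cite{LW} for that case.
Likewise, a decoder that knows the states has no use for forwarded noise.

The input, output, and state alphabets in our construction grow with the
test and with $1/\theta$. We do not know whether the capacity is
uncomputable on some fixed alphabets, or whether it can be approximated
to within a constant factor. Our argument also leaves open the case of a
noncausal helper, because it relies on the encoder choosing $U_i$ before
it learns $J_i$.

\appendix[Proof of Lemma~\ref{lem:rigid}]

Let $\epsilon=\Delta(\varphi)+1/\mu$. The constants implicit in
$O(\cdot)$ are computable from $\Omega$ and $m$. They do not depend on
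$n$, $\mu$, or $\varphi$. We call the bits $\beta_j[b]$, $j\in[n]$, the
\emph{variables of class} $b$. A \emph{literal} is a variable or its
complement. Under $\varphi$, each $a_i[k]$ is a Boolean function of the
$mn$ variables, which are independent and uniform.

We use the theorem of Friedgut, Kalai, and Naor \cite{FKN},
\cite[Sec.~2.5]{OD}: there is an absolute constant $c_0$ such that, if
the squares of the degree-one Fourier coefficients of a
$\{\pm1\}$-valued function of uniform bits sum to $1-\zeta$, then the
function differs from some literal (in $\pm1$ notation) with probability
at most $c_0\zeta$. Combining it with negatively correlated inputs, as we
do next, is Kalai's idea \cite{Kalai}.

\emph{Step 1: The registers hold literals.} Let $\beta$ and $\beta'$ be
uniform label sequences with any joint law, and let $a$ and $a'$ be their
images. Apply the definition of $\Delta(\varphi)$ to
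$(\beta,\beta',\beta,\beta')$. The product slots contribute at least
$-mNn$ to $N_\tau-N_\sigma$. Dividing by $\mu$, we obtain
\begin{multline}\label{eq:pair}
\sum_{i,k}\omega_k\Pr\bigl(a_i[k]\ne a_i'[k]\bigr)\\
\ge\sum_{i}\sum_{k=(b,\gamma)}\omega_k\Pr\bigl(\beta_i[b]\ne\beta_i'[b]\bigr)
-O(\epsilon n).
\end{multline}
Form $\beta'$ by flipping each variable independently with probability
$3/4$. Let $W_t$ be the sum of the squares of the degree-$t$ Fourier
coefficients of $(-1)^{a_i[k]}$, and let $\zeta_{i,k}=1-W_1$. Then
\begin{align}
\Pr\bigl(a_i[k]\ne a_i'[k]\bigr)
&=\frac12-\frac12\sum_t\Bigl(-\frac12\Bigr)^tW_t\nonumber\\
&\le\frac34-\frac{3}{16}\,\zeta_{i,k}.
\end{align}
By \eqref{eq:pair}, $\sum_{i,k}\zeta_{i,k}=O(\epsilon n)$. There are thus
literals $\chi_i[k]$ with
\begin{equation}\label{eq:literals}
\sum_{i,k}\Pr\bigl(a_i[k]\ne\chi_i[k]\bigr)=O(\epsilon n).
\end{equation}

\emph{Step 2: Each register permutes its own class.} The \emph{load} of a
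variable is the sum of $\omega_k$ over the pairs $(i,k)$ for which
$\chi_i[k]$ is a literal of that variable. The \emph{quota} of a variable
of class $b$ is $\sum_\gamma\omega_{(b,\gamma)}$. The total load equals
the total quota.

Apply \eqref{eq:pair} with $\beta'$ formed by flipping exactly the
variables whose load is below quota. By \eqref{eq:literals}, their total
shortfall is $O(\epsilon n)$. The total excess of the other variables is
the same. Loads and quotas are integers, so all but $O(\epsilon n)$
variables have load equal to quota.

Suppose that $\sum_kc_k\omega_k=\sum_{k\in\set{I}}\omega_k$ for
nonnegative integers $c_k$ and some $\set{I}\subseteq[L]$. By
\eqref{eq:weights}, the right-hand side is less than
$(|\set{I}|+1)(L+1)^L$, so $\sum_kc_k\le L$. Comparing digits in base
$L+1$ then shows that $(c_k)$ is the indicator of $\set{I}$.

A variable of class $b$ whose load equals its quota therefore occurs
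exactly once in each register $(b,\gamma)$. After changing
$O(\epsilon n)$ literals, which preserves \eqref{eq:literals}, we may
assume that
\begin{equation}\label{eq:perm}
\chi_i[b,\gamma]=\beta_{i\pi_{b,\gamma}}[b]\oplus s_i[b,\gamma]
\end{equation}
for some permutations $\pi_{b,\gamma}$ of $[n]$, acting on the right, and
some constant bits $s_i[b,\gamma]$. For $\gamma=o$ we define
$\chi_i[b,o]=\beta_i[b]$ and let $\pi_{b,o}$ be the identity.

\emph{Step 3: The permutations compose.} Fix a product slot, with type
$(\gamma,\gamma')$ and classes $b$ and $b'=b+d$. Define
\begin{equation}
x_j=\beta_j[b],\qquad y_j=\chi_j[b',\gamma'],\qquad j\in[n].
\end{equation}
By \eqref{eq:perm}, these literals use each variable of the two classes
exactly once. We construct four label sequences as follows. Independently
for each $j$, choose one of the multisets
\begin{equation}\label{eq:multisets}
\begin{aligned}
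&\{11,00,00,10\},&&\{11,01,01,10\},\\
&\{11,00,00,01\},&&\{11,10,10,01\}
\end{aligned}
\end{equation}
uniformly, order it uniformly, and let $(x_j,y_j)$ equal its $l$-th
element in the $l$-th sequence.

Call the four values of a literal its \emph{pattern}. The patterns of
$x_j$ and $y_j$ have the same law $\nu$: the number of ones is $1$, $2$,
or $3$ with probabilities $1/4$, $1/2$, and $1/4$, and their positions
are uniform. This law is invariant under complementation. Give the
variables of all other classes independent patterns of law $\nu$. Every
pair of bits appears four times in \eqref{eq:multisets}, so each of the
four label sequences is uniform.

No variable has a constant pattern. Every copy slot thus has two distinct
demands at every time, and its contribution to $N_\tau-N_\sigma$ is
nonnegative, whatever $\varphi$ may be. The expected contribution of the
product slots is hence at most $n\Delta(\varphi)$. By
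\eqref{eq:literals}, it is at most $O(\epsilon n)$ after we replace each
$a_i[k]$ with $\chi_i[k]$, as we now do.

Since $m>2N$, different product slots involve different unordered pairs
of classes. In every product slot other than the fixed one, both the
demand and the supply are therefore products of two literals with
independent patterns of law $\nu$. The expected contribution of such a
slot is zero.

In the fixed slot, the demand $x_jy_j$ always takes both values. The
supply at time $i$ is $(x_j\oplus s)(y_{j'}\oplus s')$ for some bit $s'$,
where $s=s_i[b,\gamma]$ and
\begin{equation}
j=i\pi_{b,\gamma},\qquad j'\pi_{b',\gamma'}=i\pi_{b',\gamma\gamma'}.
\end{equation}
If $j\ne j'$, the two factors have independent patterns. With probability
$3/64$ each has a single one and the ones are in different positions, in
which case the supply is constant. If $j=j'$ and $(s,s')\ne(0,0)$, the
supply is constant with probability at least $1/4$, because each of $00$,
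$01$, and $10$ is missing from some multiset in \eqref{eq:multisets}. It
follows that $j=j'$ and $s=0$ for all but $O(\epsilon n)$ times $i$.

Write $\pi\approx\pi'$ when two permutations differ at $O(\epsilon n)$
points. We have shown that, for every product slot,
\begin{equation}\label{eq:compose}
\pi_{b,\gamma}\,\pi_{b+d,\gamma'}\approx\pi_{b+d,\gamma\gamma'}.
\end{equation}
Since $(\gamma,o)$ is a type for every $\gamma\in\Gamma$, we have also
shown that all but $O(\epsilon n)$ of the bits $s_i[b,\gamma]$ are zero.

\emph{Step 4: An action of the free group.} For the type $(\gamma,o)$,
\eqref{eq:compose} reads $\pi_{b,\gamma}\approx\pi_{b+d,\gamma}$. Since
$m$ is prime, $d$ generates $\mathbb{Z}_m$, so
$\pi_{b,\gamma}\approx\pi_{0,\gamma}$ for all $b$. Put
$\alpha_w=\pi_{0,(1,w)}$. Whenever $v$, $w$, and $vw$ are in $\Omega$,
\eqref{eq:compose} gives
\begin{equation}
\alpha_v\alpha_w\approx\pi_{0,(2,vw)}\approx\alpha_{vw}\alpha_e.
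\end{equation}
In particular, $\alpha_e\alpha_w\approx\alpha_w\alpha_e$. The Hamming
distance between permutations is invariant under multiplication on either
side. The permutations $\psi_w=\alpha_w\alpha_e^{-1}$ thus satisfy
\begin{equation}
\psi_v\psi_w\approx\alpha_v\alpha_w\alpha_e^{-2}\approx\psi_{vw},
\end{equation}
and $\psi_e$ is the identity.

Let $\mathsf{F}$ act on $[n]$ by assigning $\psi_v$ to each generator
$v$. Then $\psi_{v^{-1}}\approx\psi_v^{-1}$, and by induction on the
length, every $w\in\Omega$ acts by a permutation that is
$\approx\psi_w$. So, for all but $O(\epsilon n)$ times $i$,
\begin{equation}\label{eq:stab}
\{w\in\Omega\colon iw=i\}=\{w\in\Omega\colon i\alpha_w=i\alpha_e\}.
\end{equation}

The expected number of times $i$ at which
$a_i[b,(1,w)]\ne\beta_{i\alpha_w}[b]$ for some $b$ and $w$ is
$O(\epsilon n)$. The labels $\beta_{i\alpha_w}$ and $\beta_{i\alpha_e}$
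are identical if $i\alpha_w=i\alpha_e$, and otherwise they agree with
probability $2^{-m}$. The set \eqref{eq:score} of the letter $a_i$ thus
equals \eqref{eq:stab}, except with a probability whose average over $i$
is at most $|\Omega|2^{-m}+O(\epsilon)$. By \eqref{eq:val}, the average
score of the sets \eqref{eq:stab} is at most $\val$. Since scores lie in
$[0,1]$, the lemma follows.\hfill\IEEEQED

\end{document}
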